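\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.0in]{geometry}
\usepackage[round,comma]{natbib}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Lemma}[theorem]{Lemma}
\newtheorem{Corollary}[theorem]{Corollary}
\newtheorem{Conjecture}[theorem]{Conjecture}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}

\title{Additive Energy of Limit Sets on the Line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Lambda\subset\R$ be the limit set of a convex co-compact hyperbolic surface, and let $\delta\in(0,1)$ be its dimension. We prove that the additive energy of $\Lambda$ at scale $r$ is $r^{-\max(2\delta,4\delta-1)+o(1)}$, the least possible for a set of this dimension. This settles a conjecture that arose from the work of \cite{DZ} on spectral gaps. We also obtain the sharp exponent for energies of every order, with arbitrary weights. It follows that the surface has only finitely many resonances with real part greater than $\delta-\delta/(2\lceil1/\delta\rceil)+\epsilon$, which is $3\delta/4+\epsilon$ when $\delta\geq1/2$. The proof adapts the approach of \cite{Algom} to affine embeddings: renormalization produces a large family of maps, and this family is played against Hochman's theorem on the growth of entropy under convolution.
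\end{abstract}

\section{Introduction}
Let $X\subset\R$ be finite and let $r>0$. The additive energy of $X$, of order $k$ and at scale $r$, is
\[
E_k(X,r)=\#\{(x_1,\dots,x_{2k})\in X^{2k}:\ |x_1+\dots+x_k-x_{k+1}-\dots-x_{2k}|\leq r\}.
\]
Suppose that $X$ is a maximal $r$-separated subset of an Ahlfors regular Cantor set of dimension $\delta$. The diagonal solutions and the Cauchy--Schwarz inequality give the lower bound in
\begin{equation}\label{eq:trivial}
r^{-\max(k\delta,\,2k\delta-1)}\lesssim E_k(X,r)\lesssim r^{-(2k-1)\delta},
\end{equation}
and the upper bound is trivial. A linear Cantor set may repeat the same additive relations at every scale, and so exceed the lower bound. For the middle-third set and $r=3^{-n}$, for instance, $E_2$ is of order $6^n$ rather than $(16/3)^n$. The question studied here is whether nonlinearity removes all of this excess.

We consider the limit set $\Lambda\subset\R$ of a convex co-compact hyperbolic surface $\Gamma\backslash\mathbb{H}^2$, and assume throughout that $\delta=\dim_H\Lambda\in(0,1)$. Definitions are recalled in Section 2. \cite{DZ} discovered that upper bounds on the additive energy of $\Lambda$ give resonance free strips for the surface. Their work led to the following Conjecture, which says that the lower bound in \eqref{eq:trivial} has the correct exponent when $k=2$.

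\begin{Conjecture}\label{conj} \citep[see][Section 5]{Dy}
For every $\epsilon>0$ there is $C$ such that for all $0<r\leq1$ and all $r$-separated $X\subset\Lambda$,
\[
E_2(X,r)\leq C\,r^{-3\delta+\min(\delta,1-\delta)-\epsilon}.
\]
\end{Conjecture}

Our main result proves this for energies of all orders, with weights, and uniformly over the images of $\Lambda$ under real M\"obius maps.

\begin{theorem}\label{main}
Let $k\in\mathbb{N}$ and $\epsilon>0$, and put $\kappa=\max(0,k\delta-1)$. There is $C=C(\Gamma,k,\epsilon)$ with the following property. Let $g\in PGL_2(\R)$, let $0<r\leq1$, and let $X\subset g(\Lambda)\cap\R$ be $r$-separated and of diameter at most $1$. Then for all $f:X\to[0,\infty)$ and $u\in\R$,
\[
\sum_{\substack{x_1,\dots,x_{2k}\in X\\ |x_1+\dots+x_k-x_{k+1}-\dots-x_{2k}-u|\leq r}}f(x_1)\cdots f(x_{2k})\ \leq\ C\,r^{-\kappa-\epsilon}\Big(\sum_{x\in X}f(x)^2\Big)^k.
\]
In particular, $E_k(X,r)=r^{-\max(k\delta,2k\delta-1)+o(1)}$ for maximal $r$-separated sets $X\subset\Lambda$, and Conjecture \ref{conj} is true.
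\end{theorem}
The last assertion is the case $f=1$, combined with \eqref{eq:trivial}. Our argument uses compactness, and gives no value for $C$.

The closest earlier results known to us are the following.
\begin{enumerate}
\item \cite{DZ} proved that $E_2(X,r)\lesssim r^{-3\delta+\alpha}$ for every regular set of dimension $\delta\in(0,1)$, with a small $\alpha>0$ depending on $\delta$ and on the regularity constant. See \cite{RS} and \cite{CT} for extensions and better constants. For limit sets, the Fourier decay theorem of \cite{BD1} gives a small $\alpha$ depending only on $\delta$.

\item By \cite{Mor} and \cite{HS}, the sum of two nonlinear dynamically defined Cantor sets has the expected dimension. This does not bound the energy, which can be dominated by an exponentially small proportion of the pairs.

\item Sharp $L^q$ estimates for convolutions of homogeneous self similar measures with incommensurable ratios are due to \cite{NPS} and \cite{Sh}. Slicing theorems in non-homogeneous settings were recently obtained by \cite{SU}; see also \cite{ARW} on absolute continuity of convolutions. \cite{Us} showed that the expected formula for $L^q$ dimensions can fail for M\"obius systems.
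\end{enumerate}

A particular difficulty in Theorem \ref{main} is that the summands are copies of one set, so they do resonate. When $k\delta<1$, the hyperplane in the Theorem meets $\Lambda^{2k}$ in a set that is larger than a Furstenberg type slicing bound would allow. We have to show that only resonances between \emph{pairs} of coordinates matter.

Our method comes from \cite{Algom}. There, one affine embedding between self similar sets is renormalized into a large family of embeddings. By Hochman's results on entropy growth, such a family cannot exist when the two sets have nearly equal dimensions. Here we renormalize an excess of additive relations. This yields exponentially many maps of the form $(x_i)\mapsto\sum_iG_i(x_i)$, with $G_i$ M\"obius, which can be applied together to one measure with no gain in dimension. Entropy growth forces them to nearly agree at a typical point. In place of the irrationality assumption of \cite{Algom}, we then use the fact that the $G_i$ have many different poles. These poles can cancel only if two of the coordinates determine each other.

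Several other ideas are borrowed. The stationary process of Step 1 is a version of the CP-chains of \cite{Fu}, which \cite{Wu} and \cite{Au} used to bound slices. The passage from weights to entropy is the duality of \cite{CC}. Steps 3 and 4 adapt to stationary processes the argument by which \cite{Ho} derives super-exponential concentration from a dimension drop; see \cite{HSo} for M\"obius maps. The comparison of entropy with algebraic dependence in an ultraproduct is modelled on a method of Hrushovski, as used by \cite{BB}.

We give two applications. The first concerns resonances. Let $G(\Gamma)$ be the infimum of those $\sigma$ for which the Selberg zeta function of $\Gamma\backslash\mathbb{H}^2$ has finitely many zeros in $\{\mathrm{Re}\,s>\sigma\}$. For $\chi\in C_c^\infty(\R^2\setminus\{x=y\})$ and $0<\hbar<1$ put
\[
\mathcal{B}f(x)=(2\pi\hbar)^{-1/2}\int|x-y|^{-2i/\hbar}\chi(x,y)f(y)\,dy,
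\]
and write $\Lambda(t)$ for the $t$-neighbourhood of $\Lambda$. We use the following criterion.

\begin{theorem}\label{fup} \citep{DZ,DZw}
Let $\beta>0$. Suppose that for every $\epsilon>0$ there is $\rho\in(0,1)$ such that, for every $\chi$ as above and every $C_1>0$,
\[
\|1_{\Lambda(C_1\hbar^\rho)}\,\mathcal{B}\,1_{\Lambda(C_1\hbar^\rho)}\|_{L^2\to L^2}=O(\hbar^{\beta-\epsilon})\quad\text{as }\hbar\to0.
\]
Then $G(\Gamma)\leq\frac12-\beta$.
\end{theorem}

\begin{Corollary}\label{gap}
For every convex co-compact hyperbolic surface with $0<\delta<1$,
\[
G(\Gamma)\ \leq\ \frac\delta2+\min_{k\geq1}\frac{\max(1,k\delta)-\delta}{2k}\ \leq\ \delta-\frac{\delta}{2\lceil1/\delta\rceil}.
\]
In particular, $G(\Gamma)\leq 3\delta/4$ whenever $\delta\geq1/2$.
\end{Corollary}

This improves the classical bound $G(\Gamma)\leq\min(\delta,\frac12)$ by an explicit amount for every $\delta<2/3$. It was known that $G(\Gamma)<\delta$ \citep{Na}, that the difference is at least an unspecified positive function of $\delta$ \citep{BD1}, and that $G(\Gamma)<\frac12$ \citep{BD2}. The explicit improvements of \cite{DZ} and \cite{DJ} tend to zero as the regularity constant of $\Lambda$ grows. At $\delta=\frac12$ we get $3/8$ for every surface, whereas inserting Conjecture \ref{conj} in the formula of \cite{DZ} gives $15/32$. The threshold $3\delta/4$ has appeared before in random models \citep{MN,EH}.

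The second application is a Fourier restriction estimate.

\begin{Corollary}\label{restr}
Let $\mu$ be the Patterson--Sullivan measure on $\Lambda$. For every $q>2\lceil1/\delta\rceil$ there is $C$ such that
\[
\|\widehat{f\,d\mu}\|_{L^q(\R)}\leq C\|f\|_{L^2(\mu)}\quad\text{for all }f\in L^2(\mu).
\]
\end{Corollary}
No measure on a set of dimension $\delta$ satisfies such an estimate with $q<2/\delta$. So when $1/\delta$ is an integer, the range is optimal up to the endpoint. The earlier examples on the line with this property that we know of are random \citep{CS,LW}.

\section{Preliminaries}
Logarithms are to base $2$. Implied constants may depend on $\Gamma$ and $k$.

\subsection{Limit sets and their charts}
The group $\Gamma<PSL_2(\R)$ is discrete and torsion free, and acts co-compactly on the convex hull of $\Lambda$ in $\mathbb{H}^2$. We recall its standard description; see \citet[Chapter 15]{Bo} and \citet[Section 2]{BD1}. After a conjugation, there are a finite alphabet with a fixed point free involution $a\mapsto\bar a$, disjoint compact intervals $I_a\subset\R$, and generators $\gamma_a$ of $\Gamma$, such that
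\[
\gamma_{\bar a}=\gamma_a^{-1},\qquad \gamma_a\big((\R\cup\{\infty\})\setminus\mathrm{int}\,I_{\bar a}\big)=I_a .
\]
A \emph{word} is a non-empty sequence $v=a_1\dots a_q$ with $a_{j+1}\neq\bar a_j$. Put
\[
\phi_v=\gamma_{a_1}\cdots\gamma_{a_{q-1}},\qquad I_v=\phi_v(I_{a_q}).
\]
Two intervals $I_v$ are nested if one word extends the other, and disjoint otherwise. We have $\Lambda=\bigcap_q\bigcup_{|v|=q}I_v$. The Patterson--Sullivan measure satisfies $\mu([x-r,x+r])\asymp r^\delta$ for $x\in\Lambda$ and $r\leq1$. If the last letter of $v$ is the first letter of $v'$, let $v*v'$ be their concatenation with this letter written once. Then $\phi_{v*v'}=\phi_v\phi_{v'}$.

Let $\Delta$ be the least distance between two of the $I_a$. A \emph{chart} is a map $g\in PGL_2(\R)$ together with a letter $a$, such that the pole $p(g)=g^{-1}(\infty)$ is $\infty$ or lies at distance at least $\Delta$ from $I_a$. Its \emph{size} is $|g(I_a)|$. If $v=a_1\dots a_q$ with $a_1=a$ and $q\geq2$, then
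\begin{equation}\label{eq:pole}
p(g\phi_v)=\gamma_{\bar a_{q-1}}\cdots\gamma_{\bar a_1}(p(g))\in I_{\bar a_{q-1}\dots\bar a_1}.
\end{equation}
So $g\phi_v$, with the letter $a_q$, is again a chart. Since $|g'(x)/g'(y)|=|y-p(g)|^2/|x-p(g)|^2$, charts have uniformly bounded distortion on their intervals. Hence there is $c\in(0,1)$ such that
\begin{equation}\label{eq:ratio}
c\leq|g(I_{v'})|/|g(I_v)|\leq1-c
\end{equation}
whenever $v$ starts with the letter of the chart $g$ and $v'$ extends $v$ by one letter. Decreasing $c$, we also have
\begin{equation}\label{eq:sep}
\mathrm{dist}(I_v,I_{v'})\geq c^q\quad\text{for distinct words $v,v'$ of length }q.
\end{equation}

\begin{Lemma}\label{cover}
There are $c_0\in(0,c]$ and $C_0$ such that, for every $g\in PGL_2(\R)$ with $0,1\in g(\Lambda)$, the set $g(\Lambda)\cap[0,1]$ is covered by at most $C_0$ sets $\tilde g(\Lambda\cap I_a)$, where $(\tilde g,a)$ is a chart of size in $[c_0,1]$.
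\end{Lemma}
\textbf{Proof} View $g$ as an isometry of $\mathbb{H}^2$. The point $g^{-1}(\frac{1+i}2)$ lies in the convex hull of $\Lambda$. Replacing $g$ by $g\gamma$ with $\gamma\in\Gamma$, we may therefore assume that $g$ belongs to a fixed compact set. Such maps are uniformly bi-Lipschitz in the spherical metric. So there is a fixed $q$ such that each $g(I_v)$ with $|v|=q$ that meets $[0,1]$ is a bounded interval of length at most $1$. For these $v$, and each one letter extension $v'$ of $v$, the map $g\phi_{v'}$ is a chart, because $p(g)\notin I_v$. Its size is bounded below, and these charts give the cover. \hfill$\Box$

\medskip
Let $\cC$ be the set of charts $(g,a)$ with size in $[c_0,1]$ and $g(\min I_a)=0$. An element of $\cC$ is determined by its letter, its pole and its signed size $g(\max I_a)$. Thus $\cC$ is compact.

Given $(g_0,a)\in\cC$ and $x_0\in\Lambda\cap I_a$, we \emph{renormalize} as follows. Let $\xi_j$ be the shortest word with $x_{j-1}\in I_{\xi_j}$ and $|g_{j-1}(I_{\xi_j})|\leq\frac12$, put $x_j=\phi_{\xi_j}^{-1}(x_{j-1})$, and let
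\begin{equation}\label{eq:ren}
g_j=2(g_{j-1}\phi_{\xi_j}-t_j),\qquad t_j=g_{j-1}(\min I_{\xi_j}).
\end{equation}
It is understood in \eqref{eq:ren} that $\xi_j$ starts with the letter of $g_{j-1}$ and ends with the letter of $g_j$. By \eqref{eq:ratio}, $g_j\in\cC$, and $\xi_j$ lies in a fixed finite set of words. Let $\cL_n$ be the set of all \emph{blocks} $(\xi_1,\dots,\xi_n)$ that arise from some $g_0$ and $x_0$. The word of a block is $v=\xi_1*\dots*\xi_n$. It has length $O(n)$. Since $g_n-2^ng_0\phi_v$ is constant, $|I_v|\asymp2^{-n}$.

\begin{Lemma}\label{count}
At most $O(n^4)$ blocks in $\cL_n$ have the same word. For $A\geq1$, an interval of length $A2^{-n}$ meets $I_v$ for at most $O(An^4)$ blocks. In particular $|\cL_n|=O(n^42^{\delta n})$.
\end{Lemma}
\textbf{Proof} A block with word $v$ is determined by which of the $O(n^2)$ inequalities $|g_0(I_{v'})|\leq2^{-j}$ hold, where $v'$ is a prefix of $v$ and $j\leq n$. Represent $g_0$ by a matrix of determinant $\pm1$ with bottom row $(y,z)$. Then
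\[
|g_0([x,x'])|=\frac{x'-x}{(yx+z)(yx'+z)},
\]
so each inequality is quadratic in $(y,z)$. The first claim follows because $N$ quadratic polynomials in two variables have $O(N^2)$ sign patterns. By \eqref{eq:ratio}, the intervals $I_v$ of length $\asymp2^{-n}$ have bounded overlap, which gives the second claim. Each of them meets $\Lambda$, which gives the third. \hfill$\Box$

\subsection{Entropy of convolutions}
Let $D_n$ be the partition of $\R$ into dyadic intervals of length $2^{-n}$, and let $D_n(x)$ be the interval containing $x$. For a probability measure $\nu$ write $H_n(\nu)=H(\nu,D_n)$ for its Shannon entropy, without normalization. Let
\[
Y_{j,q}(\nu,x)=\tfrac1qH_{j+q}\big(\nu(\,\cdot\mid D_j(x))\big)\in[0,1].
\]
We use the following standard facts \citep[Section 3]{Ho}. Entropy and conditional entropy are concave in the measure. Translating $\nu$, or moving each point by $O(2^{-n})$, changes $H_n(\nu)$ by $O(1)$. Consequently $H_n(\alpha*\nu)\geq H_n(\nu)-O(1)$. Finally, for measures on a fixed bounded interval,
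\begin{equation}\label{eq:multi}
H_\ell(\nu)=\sum_{j=1}^\ell\int Y_{j,q}(\nu,x)\,d\nu(x)+O(q).
\end{equation}

The next Theorem is the only input from additive combinatorics. It is stated in \cite{Ho} for measures on $[0,1]$, and the version below follows by a dyadic rescaling.

\begin{theorem}\label{inverse} \citep[Theorem 2.7]{Ho}
For all $\theta,R>0$ and $q\in\mathbb{N}$ there is $\eta>0$ such that the following holds for large $\ell$. Let $\alpha,\nu$ be probability measures on $[-R,R]$ with $H_\ell(\alpha*\nu)<H_\ell(\nu)+\eta\ell$. Then all but at most $\theta\ell$ of the levels $1\leq j\leq\ell$ satisfy
\[
\nu\{x:Y_{j,q}(\nu,x)>1-\theta\}>1-\theta\quad\text{or}\quad\alpha\{x:Y_{j,q}(\alpha,x)<\theta\}>1-\theta .
\]
\end{theorem}

\subsection{Poles of additive relations}
The following Lemma is an elementary relative of the classical finiteness of the space of abelian relations of a web.

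\begin{Lemma}\label{poles}
Let $K_0\subset K$ be fields and let $z_1,\dots,z_b\in K$. Suppose that $z_1$ is transcendental over $K_0$, and over $K_0(z_j)$ for every $j\neq1$. Then there is a finite set $S$ with the following property. If $f_1,\dots,f_b$ are rational functions over $K_0$, with $f_j$ defined at $z_j$ and $\sum_jf_j(z_j)=0$, then every pole of $f_1$ in $K_0$ belongs to $S$.
\end{Lemma}
\textbf{Proof} We may assume that both fields are algebraically closed. Let $V\subset\mathbb{A}^b$ be the irreducible variety over $K_0$ with generic point $(z_1,\dots,z_b)$, and let $J=\{j\neq1:z_j\notin K_0\}$. For $j\in J$ the projection $y\mapsto(y_1,y_j)$ from $V$ to $\mathbb{A}^2$ is dominant. So there is a non-empty open $V^\circ\subset V$ in which the fibers of all these projections have dimension at most $\dim V-2$. The first coordinate maps $V^\circ$ onto the complement of a finite set $S\subset K_0$.

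Suppose that $f_1$ has a pole at $p\in K_0\setminus S$. The set $V^\circ\cap\{y_1=p\}$ is non-empty and has dimension $\dim V-1$, so it is not covered by finitely many of the fibers above. It therefore contains a point $y$ such that, for all $j\in J$, $y_j$ is not a pole of $f_j$. Then $f_1(z_1)=-\sum_{j\neq1}f_j(z_j)$ belongs to the local ring of $V$ at $y$. But $1/f_1(z_1)$ belongs to the maximal ideal of this ring, a contradiction. \hfill$\Box$

\section{Proof of Theorem \ref{main} and Corollaries \ref{gap} and \ref{restr}}
\textbf{Proof of Theorem \ref{main}} Put $m=2k$, and suppose that the Theorem fails for some $\epsilon>0$. The case $|X|=1$ is trivial, and after an affine change of variable we may assume that $\min X=0$ and $\max X=1$. Use Lemma \ref{cover} to split the sum into at most $C_0^m$ parts. Absorb the signs into the charts and the translations into $u$. We obtain, for arbitrarily large $n$, charts $(g_0^i,a_i)\in\cC$, $2^{-n-1}$-separated sets $X_i\subset g_0^i(\Lambda\cap I_{a_i})$, weights $f_i:X_i\to[0,\infty)$ for $1\leq i\leq m$, and $u_0\in\R$, such that
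\begin{equation}\label{eq:bad}
W:=\sum_{\substack{y_i\in X_i\\|y_1+\dots+y_m-u_0|\leq2^{-n}}}\prod_if_i(y_i)\ \geq\ 2^{(\kappa+\epsilon)n}\prod_i\|f_i\|_2>0 .
\end{equation}
Here $n$ is unbounded because, for $r$ bounded below, the Theorem follows from the Cauchy--Schwarz inequality.

\medskip
\textbf{Step 1} We renormalize \eqref{eq:bad} to obtain an ergodic process. Let $Z=(Z^1,\dots,Z^m)$ be a random tuple from the sum, chosen with probability $W^{-1}\prod_if_i(y_i)$. Then
\[
\log W=H(Z)+\sum_i\E\log f_i(Z^i).
\]
Jensen's inequality gives $H(Z^i)+2\E\log f_i(Z^i)\leq2\log\|f_i\|_2$. Hence
\begin{equation}\label{eq:dual}
H(Z)-\tfrac12\sum_iH(Z^i)\geq(\kappa+\epsilon)n.
\end{equation}

Renormalize each $g_0^i$ at the point $x_0^i=(g_0^i)^{-1}(Z^i)$, obtaining $g_j^i,\xi_j^i,t_j^i,x_j^i$. We omit the superscript to denote the $m$-tuple, and use a superscript $A\subset[m]=\{1,\dots,m\}$ for the coordinates in $A$. We write $\xi_{[j,j']}=(\xi_j,\dots,\xi_{j'})$. Define
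\begin{equation}\label{eq:u}
u_j=2\Big(u_{j-1}-\sum_it_j^i\Big).
\end{equation}
Then $u_j-\sum_ig_j^i(x_j^i)=2^j(u_0-\sum_iZ^i)$, so $|u_j|\leq m+1$ for $j\leq n$. Let $\pi_j$ be the conditional law of $(\xi_{j+1},\xi_{j+2},\dots)$ given $\xi_{[1,j]}$. For $1\leq j\leq n$, the state $\omega_j=(g_j,\xi_j,u_j,\pi_j)$ is a function of $\xi_{[1,j]}$, with values in a fixed compact metric space.

The block $\xi_{[1,n]}$ determines $Z$ up to $O(1)$ possibilities, and $Z^i$ determines $\xi^i_{[1,n]}$. So for every $\ell$ the chain rule gives
\begin{equation}\label{eq:chain}
H(Z)\leq\sum_{j=0}^{n-1}H(\xi_{j+1}\mid\xi_{[1,j]})+O(1),\qquad
H(Z^i)\geq\frac1\ell\sum_{j=0}^{n-\ell}H(\xi^i_{[j+1,j+\ell]}\mid\xi_{[1,j]}).
\end{equation}
For the second inequality, sum over each residue class of $j$ modulo $\ell$ separately. Every summand in \eqref{eq:chain} is the expectation of a continuous function of $\pi_j$.

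Extend $(\omega_j)_{j=1}^n$ by a constant to a two-sided sequence, and average the laws of its first $n$ shifts. Let $\PP$ be a weak limit of these averages as $n\to\infty$. It is invariant under the shift $T$. Writing $\cP=\sigma(\omega_j:j\leq0)$, we have:
\begin{itemize}
\item[(P1)] Almost surely, \eqref{eq:ren} and \eqref{eq:u} hold for all $j\in\mathbb{Z}$, and $\xi^i_{[j+1,j+\ell]}\in\cL_\ell$ for all $i,j,\ell$.
\item[(P2)] The conditional law of $(\xi_1,\xi_2,\dots)$ given $\cP$ is $\pi_0$.
\end{itemize}
Indeed, (P1) consists of closed conditions, each on finitely many coordinates. Property (P2) says that $\E[F\cdot(1_{\{\xi_{[1,\ell]}=w\}}-\pi_0[w])]=0$ for every block $w$ and every continuous function $F$ of finitely many $\omega_j$, $j\leq0$. This also passes to the limit.

For $A\subset[m]$ the sequence $H(\xi^A_{[1,\ell]}\mid\cP)$ is superadditive, so we may define
\[
s_A=\lim_{\ell\to\infty}\tfrac1\ell H(\xi^A_{[1,\ell]}\mid\cP).
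\]
Note that $s_{[m]}\geq H(\xi_1\mid\cP)$. Letting $n\to\infty$ and then $\ell\to\infty$ in \eqref{eq:dual} and \eqref{eq:chain}, we get
\begin{equation}\label{eq:excess}
s_{[m]}-\tfrac12\sum_is_i\geq\kappa+\epsilon .
\end{equation}
Invariant sets belong to $\cP$ modulo null sets. So almost every ergodic component of $\PP$ satisfies (P1) and (P2), and by bounded convergence $s_A$ is the average of its values on the components. We may therefore assume that $\PP$ is ergodic. From now on we work only with this process, and $n$ is a free variable.

Let $x_j^i\in\Lambda$ be the common point of the intervals $I_{\xi^i_{j+1}*\dots*\xi^i_{j+\ell}}$, $\ell\geq1$. Iterating \eqref{eq:ren} and \eqref{eq:u}, and using that $u_j$ is bounded, we obtain
\begin{equation}\label{eq:level}
g_0^i(x_0^i)=\sum_{j\geq1}2^{1-j}t_j^i,\qquad\sum_{i=1}^mg_0^i(x_0^i)=u_0 .
\end{equation}

\medskip
\textbf{Step 2} We find a set of coordinates, no two of which determine each other, whose sum has a dimension drop. Let $h_A=\lim\frac1\ell H(\xi^A_{[1,\ell]})$, with $h_\emptyset=0$. By Lemma \ref{count}, $h_A\leq|A|\delta$. Call $i$ and $j$ \emph{linked} if $h_{\{i,j\}}=h_i=h_j$. This means that each of $\xi^i_{[1,\ell]}$ and $\xi^j_{[1,\ell]}$ has entropy $o(\ell)$ given the other, so it is an equivalence relation. If $A$ is an equivalence class then $s_A=s_i$ for each $i\in A$. In particular $s_A\leq\frac12\sum_{i\in A}s_i$ when $|A|\geq2$.

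Let $S$ be the set of indices linked to no other index. Let $B\subset S$ consist of $\min(k,|S|)$ indices with the largest values of $s_i$. Since $|S\setminus B|\leq|B|$, we have $\sum_{i\in S\setminus B}s_i\leq\frac12\sum_{i\in S}s_i$. By subadditivity $s_{B^c}\leq\frac12\sum_{i=1}^ms_i$, and \eqref{eq:excess} gives
\begin{equation}\label{eq:B}
s_{[m]}-s_{B^c}\geq\kappa+\epsilon .
\end{equation}
In particular $B\neq\emptyset$. Write $\zeta_j=\xi_j^B$ and $h=h_B$, and let $\cF_j$ be the completion of $\sigma(\zeta_l:l\leq j)$.

We claim that $g_0^i$ is $\cF_0$-measurable for $i\in B$. By \eqref{eq:pole}, the pole of $g_0^i$ lies in arbitrarily short intervals determined by $(\xi^i_l)_{l\leq0}$. So the poles and letters of all the $g_j^i$, $j\leq0$, are $\cF_0$-measurable. Let $\lambda_j$ be the signed size of $g^i_j$. By \eqref{eq:ren}, $\lambda_j/\lambda_{j-1}$ is positive and depends only on $\xi_j^i$ and $p(g^i_{j-1})$. Thus the sign of $\lambda_0$ is constant by ergodicity, and
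\[
\log|\lambda_0|-\frac1n\sum_{j=1}^n\log|\lambda_{-j}|
\]
is $\cF_0$-measurable. The average tends to a constant by the ergodic theorem, and the claim follows.

Put
\[
U_j=\sum_{i\in B}g_j^i(x_j^i)\in[-m,m],\qquad U=U_0,\qquad c_j=\sum_{i\in B}\sum_{l=1}^j2^{1-l}t_l^i .
\]
For $j\geq0$ the variable $c_j$ is $\cF_j$-measurable, and
\begin{equation}\label{eq:selfsim}
U=c_j+2^{-j}U_j .
\end{equation}
Let $\nu_j=\nu_0\circ T^j$ be the conditional law of $U_j$ given $\cF_j$. We next show that for some constant $d$,
\begin{equation}\label{eq:d}
\tfrac1nH_n(\nu_0)\to d\quad\text{in }L^1(\PP).
\end{equation}
By \eqref{eq:selfsim} and the concavity of conditional entropy,
\[
H_{j+\ell}(\nu_0)-H_j(\nu_0)\geq\E[H_\ell(\nu_j)\mid\cF_0]-O(1).
\]
Summing over $0\leq j<n$ gives
\[
\frac{H_n(\nu_0)}n\geq\E\Big[\frac1n\sum_{j<n}\frac{H_\ell(\nu_j)}\ell\ \Big|\ \cF_0\Big]-O\Big(\frac1\ell+\frac\ell n\Big).
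\]
As $n\to\infty$, the conditional expectation tends to $\E H_\ell(\nu_0)/\ell$ in $L^1$. Set $d=\limsup_\ell\E H_\ell(\nu_0)/\ell$. Then $\E(d-H_n(\nu_0)/n)^+\to0$, and this implies \eqref{eq:d}.

By \eqref{eq:level}, $\cP$ and $\xi^{B^c}_{[1,n]}$ determine $U$ up to $O(2^{-n})$. Therefore
\[
H(\xi_{[1,n]}\mid\cP)\leq H(\xi^{B^c}_{[1,n]}\mid\cP)+H(\zeta_{[1,n]}\mid\cF_0,D_n(U))+O(1).
\]
We have $H(\zeta_{[1,n]}\mid\cF_0)=hn$ and $H(D_n(U)\mid\cF_n)=O(1)$. So by \eqref{eq:d} the second term on the right is $(h-d)n+o(n)$. Now \eqref{eq:B} gives $h-d\geq\kappa+\epsilon$. Since $h\leq k\delta\leq1+\kappa$, we conclude that
\begin{equation}\label{eq:drop}
d<\min(1,h).
\end{equation}
The remaining steps deduce from \eqref{eq:drop} that two indices of $B$ are linked, contrary to the choice of $B$.

\medskip
\textbf{Step 3} We show that convolution increases the entropy of $\nu_0$. Precisely, for every $\theta\in(0,1)$ there is $\eta>0$ such that for all large $\ell$, outside an event of probability at most $\theta$, every probability measure $\alpha$ on $[0,1]$ satisfies
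\begin{equation}\label{eq:growth}
H_\ell(\alpha)\geq\theta\ell\quad\Longrightarrow\quad H_\ell(\alpha*\nu_0)\geq H_\ell(\nu_0)+\eta\ell .
\end{equation}

Let $t$ be uniform in $[0,1]$ and independent of the process. Let $\nu_0^t$ be the translate of $\nu_0$ by $t$. Fix $q$, and put $Y_j=Y_{j,q}(\nu_0^t,U+t)$ and $q'=\lfloor\sqrt q\rfloor$. Let $A_j$ be the event that the interval $t+c_{j+q'}+2^{-j-q'}[-m,m]$ lies in a single element of $D_j$. Its complement has probability $O(2^{-q'})$. On $A_j$, the law of $U+t$ given $\cF_{j+q'}$, $t$ and $D_j(U+t)$ is a translated copy of $\nu_{j+q'}$ scaled by $2^{-j-q'}$. By concavity,
\[
Y_j\geq\E\big[1_{A_j}\tfrac1qH_{q-q'}(\nu_{j+q'})\ \big|\ \cF_0,t,D_j(U+t)\big]-O(1/q).
\]
By \eqref{eq:d}, it follows that $\E(d-Y_j)^+\to0$ as $q\to\infty$, uniformly in $j$. On the other hand, for fixed $q$, \eqref{eq:multi} and \eqref{eq:d} give $\frac1\ell\sum_{j=1}^\ell\E Y_j\to d$. Hence
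\[
\lim_{q\to\infty}\limsup_{\ell\to\infty}\frac1\ell\sum_{j=1}^\ell\E|Y_j-d|=0 .
\]

Let $\theta_1=\min(\theta/6,(1-d)/2)$, which is positive by \eqref{eq:drop}. Choose $q$ such that
\[
\frac1\ell\sum_{j=1}^\ell\PP(Y_j>1-\theta_1)\leq\theta\theta_1
\]
for all large $\ell$. By Markov's inequality, outside an event of probability at most $\theta$, the measure $\nu_0$ has a translate $\nu=\nu_0^t$ with
\[
\sum_{j=1}^\ell\nu\{x:Y_{j,q}(\nu,x)>1-\theta_1\}\leq\theta_1\ell .
\]
Apply Theorem \ref{inverse} with $\theta_1$, $m+1$ and $q$, and let $2\eta$ be the resulting constant. For our $\nu$, its first alternative holds at no more than $2\theta_1\ell$ levels. If the conclusion of \eqref{eq:growth} fails and $\ell$ is large, the second alternative therefore holds at all but $3\theta_1\ell$ levels. Then \eqref{eq:multi} gives $H_\ell(\alpha)\leq5\theta_1\ell+O(q)<\theta\ell$. This proves \eqref{eq:growth}.

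\medskip
\textbf{Step 4} We show that many different initial blocks, followed by the same continuation, give almost the same value of $U$. For $j\geq n$ let $\cG_j=\cF_0\vee\sigma(\zeta_{[n+1,j]})$, which depends also on $n$. We claim that for every fixed integer $C\geq2$, with $N=Cn$,
\begin{equation}\label{eq:hidden}
H(\zeta_{[1,n]}\mid\cG_N,D_N(U))\geq(h-d)n-o(n).
\end{equation}
We have $H(\zeta_{[1,n]}\mid\cG_N)\geq hN-H(\zeta_{[n+1,N]})=hn-o(n)$. Put $e_j=H(D_j(c_j)\mid\cG_j)$. By \eqref{eq:selfsim}, it suffices to prove that $e_N\leq dn+o(n)$. Note that $e_n=dn+o(n)$ and $e_{j+1}\leq e_j+O(1)$.

Fix $\theta$, take $\eta$ from Step 3, and fix a large $\ell$. Below, the terms $O(1)$ do not depend on $\theta$, $\ell$ or $n$. The bounded variable $\tau_j=2^j(c_{j+\ell}-c_j)=c_\ell\circ T^j$ is $\cF_{j+\ell}$-measurable. Let $\hat U_j=2^{-\ell}\lfloor2^\ell U_j\rfloor$. Let $\hat\nu_j$ be its conditional law given $\cF_j$, and $\beta_j$ its conditional law given $\zeta_{[j-R+1,j]}$. By stationarity and martingale convergence, we can choose $R$, independent of $j$, so that
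\[
H(D_\ell(\tau_j)\mid\zeta_{[j-R+1,j+\ell]})\leq1,
\]
and so that the expected total variation distance $\E\|\hat\nu_j-\beta_j\|$ is as small as we wish in terms of $\ell$.

Let $j\geq n+R$. Put $\cH_j=\cG_j\vee\sigma(D_j(c_j))\subset\cF_j$, and let $\alpha_j$ be the conditional law of the fractional part $\{2^jc_j\}$ given $\cH_j$. Since $c_{j+\ell}=c_j+2^{-j}\tau_j$, the chain rule gives
\begin{equation}\label{eq:inc}
e_{j+\ell}\leq e_j+\E H_\ell(\alpha_j)+O(1).
\end{equation}

The conditional law of $\{2^jc_j\}+\hat U_j$ given $\cH_j$ is the conditional expectation of the translate of $\hat\nu_j$ by $\{2^jc_j\}$. Since $\beta_j$ is $\cH_j$-measurable, replacing $\hat\nu_j$ by $\beta_j$ turns this law into $\alpha_j*\beta_j$. So its expected distance from $\alpha_j*\hat\nu_j$ is at most $2\E\|\hat\nu_j-\beta_j\|$. For fixed $\ell$, the function $H_\ell$ is bounded and uniformly continuous in total variation on the measures in question. Thus, if $R$ was chosen large enough, \eqref{eq:selfsim} gives
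\begin{align*}
H(D_{j+\ell}(U)\mid\cF_0,D_j(U))&\geq H(D_{j+\ell}(U)\mid\cH_j)-O(1)\\
&\geq\E H_\ell(\alpha_j*\nu_j)-O(1)\\
&\geq\E H_\ell(\nu_0)+\eta\ell(p_j-\theta)-O(1),
\end{align*}
where $p_j=\PP(H_\ell(\alpha_j)\geq\theta\ell)$. The last line uses \eqref{eq:growth} for $\nu_j$, which holds for all $\alpha$ simultaneously.

Average over those $j\in\{n+R,n+R+\ell,\dots\}$ with $j+\ell\leq N$. The left side telescopes, and by \eqref{eq:d} its average tends to $d\ell$ as $n\to\infty$. So the average $\bar p$ of the $p_j$ satisfies
\[
\limsup_{n\to\infty}\bar p\leq\theta+\frac{d\ell-\E H_\ell(\nu_0)+O(1)}{\eta\ell}\leq2\theta
\]
if $\ell$ was chosen large enough. Here we used that $\eta$ does not depend on $\ell$. Since $\E H_\ell(\alpha_j)\leq(\theta+p_j)\ell$, summing \eqref{eq:inc} gives
\[
e_N\leq e_n+(3\theta+O(1/\ell))N+o(n).
\]
As $\theta$ and $1/\ell$ are arbitrarily small, \eqref{eq:hidden} follows.

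By a diagonal argument there are integers $L=L_n$, with $L_n/n\to\infty$, such that \eqref{eq:hidden} holds with $N=n+L$. We fix these from now on. There are then $b>0$, an index of $B$ which we call $1$, and an infinite set $\mathcal{N}\subset\mathbb{N}$, such that
\[
H(\xi^1_{[1,n]}\mid\cG_N,D_N(U))\geq bn\quad\text{for }n\in\mathcal{N}.
\]
In particular $h_1>0$. For large $n$ we have $\log|\cL_n|\leq n$. So on an event $\Omega_n$ of probability at least $b/2$, this conditional law of $\xi^1_{[1,n]}$ has at least $2^{bn/2}$ atoms.

Consider an outcome in $\Omega_n$, outside a null set, with $n\in\mathcal{N}$ large. Each atom is realized by an outcome that satisfies (P1) and has the same $g_0^B$, $\zeta_{[n+1,N]}$ and $D_N(U)$. By Lemma \ref{count} and the pigeonhole principle, we can select $n$ of these outcomes so that the words of their blocks $\xi^1_{[1,n]}$ are distinct and have equal length. These words all end with the first letter of $\xi^1_{n+1}$. For $i\in B$, let $v(i,l)$ be the word of $\xi^i_{[1,n]}$ in the $l$-th selected outcome, and put $G_i^{(l)}=g_0^i\phi_{v(i,l)}$. With $x_n^i$ and $U$ referring to the original outcome, we have for $1\leq l\leq n$:
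\begin{itemize}
\item[(a)] $|(G_i^{(l)})'(x_n^i)|\asymp2^{-n}$ for all $i\in B$.
\item[(b)] $\sum_{i\in B}G_i^{(l)}(x_n^i)=U+O(2^{-L})$.
\item[(c)] The poles of $G_1^{(1)},\dots,G_1^{(n)}$ lie in $\bigcup_aI_a$, at mutual distances at least $2^{-O(n)}$.
\end{itemize}
Here (a) is bounded distortion, and (c) follows from \eqref{eq:pole} and \eqref{eq:sep}. The identity in (b) holds with no error if we use the values of $x_n^i$ and $U$ from the $l$-th outcome, and these differ from the original values by $O(2^{-L})$.

\medskip
\textbf{Step 5} We show that an approximate polynomial relation among the $x_n^i$ forces a relation among the entropies. Let $\cM_n$ be the set of entries of the matrices of determinant $\pm1$ that represent the maps $g_0^i\phi_v$, where $i\in B$ and $v$ is the word of a block in $\cL_n$. This set is $\cF_0$-measurable. Its cardinality and the absolute values of its elements are at most $2^{O(n)}=2^{o(L)}$.

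Let $i\in B$ and $J\subset B\setminus\{i\}$, put $A=J\cup\{i\}$, and suppose that $h_A>h_J$. Let $\rho\in(0,1)$ be rational, and put $\rho'=\rho(h_A-h_J)/2$, so that $0<\rho'<\rho$. Let $Q(z,z^J,\mathbf{y})$ be a polynomial with integer coefficients, where $\mathbf{y}$ is a finite tuple of variables. We claim that the event
\begin{equation}\label{eq:event}
\begin{gathered}
\text{there is a tuple $\mathbf{y}$ from $\cM_n$ such that}\\
|Q(x_n^i,x_n^J,\mathbf{y})|\leq2^{-\rho L}\quad\text{and}\quad|\partial_zQ(x_n^i,x_n^J,\mathbf{y})|\geq2^{-\rho'L}
\end{gathered}
\end{equation}
has probability tending to $0$ as $n\to\infty$.

Let $M=\lfloor\rho L\rfloor$ and $w=\zeta_{[n+1,n+M]}$. Fix $\mathbf{y}$ and $w^J$. Then $x_n^J$ is within $O(2^{-M})$ of a fixed point $z_0^J$. So \eqref{eq:event} places $x_n^i$ in the set of those $z$ for which
\[
|Q(z,z_0^J,\mathbf{y})|\leq2^{-M+o(L)},\qquad|\partial_zQ(z,z_0^J,\mathbf{y})|\geq2^{-\rho'L-1}.
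\]
This set is a union of $O_Q(1)$ intervals of length at most $2^{-M+\rho'L+o(L)}$. By Lemma \ref{count}, there remain at most $2^{\rho'L+o(L)}$ possibilities for $w^i$. Letting $\mathbf{y}$ vary multiplies this number by $2^{o(L)}$.

By the Shannon--McMillan theorem, with probability $1-o(1)$ the block $w$ is typical, meaning that $w^J$ has probability $2^{-Mh_J+o(L)}$ and $w^A$ has probability $2^{-Mh_A+o(L)}$. When \eqref{eq:event} holds and $w$ is typical, $w$ thus belongs to an $\cF_0$-measurable set of blocks whose mass, under the unconditional law of $w$, is at most
\[
2^{Mh_J+\rho'L-Mh_A+o(L)}=2^{-\rho'L+o(L)}.
\]
Let $p$ be the probability that $w$ belongs to this set. Compare the joint law of $w$ and the past with the product of their laws. The data processing inequality for relative entropy gives
\[
p\cdot(\rho'L-o(L))-1\leq H(w)-H(w\mid\cF_0)\leq H(w)-H(w\mid\cF_n)=H(w)-hM=o(L).
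\]
Hence $p\to0$, which proves the claim.

There are countably many choices of $(i,J,\rho,Q)$, and $\PP(\Omega_n)\geq b/2$. So for each large $n\in\mathcal{N}$ we can fix one outcome satisfying (a)--(c), in such a way that for each choice of $(i,J,\rho,Q)$ the event \eqref{eq:event} occurs for only finitely many $n$. All quantities below refer to these outcomes.

\medskip
\textbf{Step 6} We pass to a field in which the relations (b) are exact. Fix a non-principal ultrafilter $\mathcal{U}$ on $\mathcal{N}$. Let $\mathcal{O}$ be the ring of real sequences $(y_n)$ with
\[
\lim_{\mathcal{U}}\frac{\log|y_n|}{L_n}\leq0,
\]
where $\log0=-\infty$. Let $\mathfrak{m}$ be the ideal of sequences for which the limit is negative. Every element of $\mathcal{O}\setminus\mathfrak{m}$ is invertible modulo $\mathfrak{m}$, so $K=\mathcal{O}/\mathfrak{m}$ is a field, of characteristic zero. Let $K_0$ be the subfield generated by the classes of the sequences with $y_n\in\cM_n$. Let $z_i\in K$ be the class of $(x_n^i)_n$. For $i\in B$ and $J\subset B\setminus\{i\}$ we have
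\begin{equation}\label{eq:alg}
z_i\text{ is algebraic over }K_0(z_j:j\in J)\quad\Longrightarrow\quad h_{J\cup\{i\}}=h_J .
\end{equation}
Indeed, the minimal polynomial of $z_i$ is separable. Clearing denominators, we get an integer polynomial $Q$ and a tuple $\mathbf{y}$ of generators of $K_0$ such that $Q$ vanishes at $(z_i,(z_j)_{j\in J},\mathbf{y})$ and $\partial_zQ$ does not. If $h_{J\cup\{i\}}>h_J$, then for some rational $\rho$ the event \eqref{eq:event} occurs for all $n$ in a member of $\mathcal{U}$. This was excluded in Step 5.

For each $l\in\mathbb{N}$, the matrices of the $G_i^{(l)}$, defined for all large $n\in\mathcal{N}$, give a matrix over $K_0$ of determinant $\pm1$. Denote the corresponding M\"obius map by $\mathbf{G}_i^{(l)}$. By (a), its denominator does not vanish at $z_i$. By (b),
\[
\sum_{i\in B}\big(\mathbf{G}_i^{(l)}-\mathbf{G}_i^{(1)}\big)(z_i)=0\quad\text{for all }l .
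\]
By (c), the poles of the maps $\mathbf{G}_1^{(l)}$ are distinct elements of $K_0$. So for $l\geq2$, the function $\mathbf{G}_1^{(l)}-\mathbf{G}_1^{(1)}$ has a pole at the pole of $\mathbf{G}_1^{(l)}$, and infinitely many different poles occur in these relations.

Since $h_1>0$, \eqref{eq:alg} with $J=\emptyset$ shows that $z_1$ is transcendental over $K_0$. By Lemma \ref{poles}, $z_1$ must then be algebraic over $K_0(z_j)$ for some $j\in B\setminus\{1\}$. By the exchange property, $z_j$ is algebraic over $K_0(z_1)$. Applying \eqref{eq:alg} twice gives $h_{\{1,j\}}=h_j=h_1$. So $1$ and $j$ are linked, which contradicts $B\subset S$. \hfill$\Box$

\bigskip
\textbf{Proof of Corollary \ref{gap}} Fix $k$, and put $p=2k$ and $\kappa=\max(0,k\delta-1)$. We first show that for every $\epsilon>0$, uniformly over translates $\Lambda'$ of $\Lambda$,
\begin{equation}\label{eq:Lp}
\|\mathcal{B}f\|_p^p\lesssim_{\epsilon,\chi}\hbar^{-\kappa-4\epsilon}\|f\|_2^p\quad\text{if }\mathrm{supp}\,f\subset\Lambda'(\hbar).
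\end{equation}
We apply Theorem \ref{main} twice at the scale $r=\hbar^{1/2}$, freezing the phase each time, as is done in variable coefficient decoupling \citep{BHS}. By rescaling and varying $u$, the Theorem applies to sets of diameter $O(1)$ and separation $\gtrsim r$, with tolerance $Ar$ in place of $r$, at the cost of a factor $O(A)$ for $A\geq1$.

Using a partition of unity, assume that $\chi$ is supported in the interior of $J\times J'$, where $J,J'$ are disjoint compact intervals. We may assume that $f$ is supported in the projection of $\mathrm{supp}\,\chi$ to $J'$, and that $\hbar$ is small. Write $\varphi(x,y)=-2\ln|x-y|$. Below, $\sum\pm$ denotes a sum with $k$ plus signs followed by $k$ minus signs.

Let $X$ be a maximal $r$-separated subset of $\Lambda'\cap J'$. Write $f=\sum_{y\in X}f_y$, where the $f_y$ are restrictions of $f$ to disjoint subsets of the intervals $[y-2r,y+2r]$. Let $(\psi_\iota)$ be a smooth non-negative partition of unity on $J$ at scale $r$, with $\psi_\iota$ supported within $2r$ of a point $x_\iota\in J$. Expand $\int\psi_\iota|\mathcal{B}f|^{2k}$ as a sum over $(y_1,\dots,y_{2k})\in X^{2k}$. Each term is an integral over $x$ and over points $y_i'$ with $|y_i'-y_i|\leq2r$, with phase $\hbar^{-1}\sum\pm\varphi(x,y_i')$. In the variable $(x-x_\iota)/r$, the derivative of this phase is
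\[
r^{-1}\sum\pm g_\iota(y_i)+O(1),\qquad\text{where }g_\iota(y)=\partial_x\varphi(x_\iota,y)=\frac2{y-x_\iota}.
\]
The higher derivatives of the phase, and all derivatives of the amplitude, are $O(1)$. Integrating by parts, the terms with $|\sum\pm g_\iota(y_i)|>\hbar^{-\epsilon}r$ contribute $O(\hbar^{10})\|f\|_2^p$ in total.

By H\"older's inequality, each remaining term is at most $\prod_i\|\mathcal{B}f_{y_i}\|_{L^p(\psi_\iota)}$. The map $g_\iota$ is M\"obius and uniformly bi-Lipschitz on $J'$. So Theorem \ref{main}, applied to $g_\iota(X)$, gives
\[
\int\psi_\iota|\mathcal{B}f|^p\lesssim\hbar^{-2\epsilon}r^{-\kappa}\Big(\sum_{y\in X}\|\mathcal{B}f_y\|^2_{L^p(\psi_\iota)}\Big)^k+\hbar^{10}\|f\|_2^p .
\]
Summing over $\iota$ and using Minkowski's inequality,
\begin{equation}\label{eq:first}
\|\mathcal{B}f\|_p^p\lesssim\hbar^{-2\epsilon}r^{-\kappa}\Big(\sum_{y\in X}\|\mathcal{B}f_y\|_p^2\Big)^k+\|f\|_2^p .
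\end{equation}

Now fix $y\in X$, and let $X_y$ be a maximal $\hbar$-separated subset of $\Lambda'\cap[y-3r,y+3r]$. Split $f_y$ as before into pieces $f_{y,z}$, $z\in X_y$, supported within $2\hbar$ of $z$. By Cauchy--Schwarz, $\|\mathcal{B}f_{y,z}\|_\infty\lesssim\|f_{y,z}\|_2$. Expand $\int|\mathcal{B}f_y|^{2k}$ as a sum over $(z_1,\dots,z_{2k})\in X_y^{2k}$. Since $r^2=\hbar$, Taylor's formula at $y$ shows that the phase is
\[
\hbar^{-1}\,\partial_y\varphi(x,y)\sum\pm z_i
\]
plus a function all of whose $x$-derivatives are $O(1)$. As $\partial_x\partial_y\varphi\neq0$ on $J\times J'$, the terms with $|\sum\pm z_i|>\hbar^{1-\epsilon}$ contribute $O(\hbar^{10})\|f_y\|_2^p$. The set $r^{-1}X_y$ is $r$-separated, has diameter at most $6$, and lies in a M\"obius image of $\Lambda$. So Theorem \ref{main} gives
\[
\|\mathcal{B}f_y\|_p^p\lesssim\hbar^{-2\epsilon}r^{-\kappa}\|f_y\|_2^p .
\]
Together with \eqref{eq:first}, this proves \eqref{eq:Lp}.

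The set $\Lambda(C_1\hbar^\rho)$ is covered by $O(\hbar^{\rho-1})$ translates of $\Lambda(\hbar)$, and has Lebesgue measure $O(\hbar^{\rho(1-\delta)})$. By \eqref{eq:Lp} and H\"older's inequality, the norm in Theorem \ref{fup} is at most a constant times
\[
\hbar^{\rho-1}\cdot\hbar^{\rho(1-\delta)(\frac12-\frac1p)}\cdot\hbar^{-(\kappa+4\epsilon)/p}.
\]
Taking $\rho$ close to $1$, we see that the estimate required there holds with $\beta=(1-\delta)(\frac12-\frac1{2k})-\frac\kappa{2k}$. Thus
\[
G(\Gamma)\leq\frac12-\beta=\frac\delta2+\frac{\max(1,k\delta)-\delta}{2k}.
\]
If $\beta\leq0$, this follows instead from the classical bound $G(\Gamma)\leq\frac12$. The second inequality of the Corollary is the case $k=\lceil1/\delta\rceil$. \hfill$\Box$

\bigskip
\textbf{Proof of Corollary \ref{restr}} Let $k=\lceil1/\delta\rceil$ and $p=2k$, so that $\kappa=k\delta-1$. Let $R\geq1$, and let $X$ be a maximal $R^{-1}$-separated subset of $\Lambda$. Majorize $1_{[-R,R]}$ by a non-negative function whose Fourier transform is $O(R)$ and is supported in $[-R^{-1},R^{-1}]$. Expanding the $p$-th power, and using Theorem \ref{main} and then Cauchy--Schwarz, we get
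\[
\int_{-R}^R|\widehat{f\,d\mu}|^p\lesssim R^{1+\kappa+\epsilon}\Big(\sum_{x\in X}\Big(\int_{|y-x|\leq1/R}|f|\,d\mu\Big)^2\Big)^k\lesssim R^\epsilon\|f\|_{L^2(\mu)}^p .
\]
By duality, translation and modulation, $\|\hat F(\cdot+t)\|_{L^2(\mu)}\lesssim R^\epsilon\|F\|_{p'}$ for all $t\in\R$ and all $F$ supported in an interval of length $R$.

We remove the factor $R^\epsilon$ by the usual Tomas--Stein argument. It suffices to show that convolution with the inverse Fourier transform $\check\mu$ maps $L^{q'}$ to $L^q$. Let $(\psi_R)$, $R=1,2,4,\dots$, be a smooth dyadic partition of unity on $\R$, and put $T_RF=F*(\psi_R\check\mu)$. The multiplier $\mu*\hat\psi_R$ of $T_R$ is a superposition of translates of $\mu$ with total weight $O(1)$. So
\[
|\langle T_RF,F'\rangle|\lesssim R^{2\epsilon}\|F\|_{p'}\|F'\|_{p'}
\]
when $F$ and $F'$ are supported in intervals of length $R$. Only intervals at distance $O(R)$ interact, and $p'\leq2$, so $\|T_R\|_{p'\to p}\lesssim R^{2\epsilon}$. By \cite{BD1} there is $\alpha>0$ with $|\hat\mu(t)|\lesssim|t|^{-\alpha}$, and so $\|T_R\|_{1\to\infty}\lesssim R^{-\alpha}$. For $q>p$ and small $\epsilon$, interpolation bounds $\|T_R\|_{q'\to q}$ by a negative power of $R$. Summing over $R$ completes the proof. \hfill$\Box$

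\section{Concluding remarks}
\begin{enumerate}
\item Theorem \ref{main} says that, up to a factor $r^{-\epsilon}$, the discretizations of $\Lambda$ are $\Lambda(p)$ sets in the sense of Rudin for every even integer $p\leq2/\delta$. Is this true for $p=2/\delta$ itself? Our proof counts solutions of an equation, and so it only reaches even exponents. For this reason Corollary \ref{gap} gives nothing new when $\delta\geq2/3$.

\item \cite{JN} conjectured that $G(\Gamma)=\delta/2$. We do not prove this. For $\delta=\frac12$, Corollary \ref{gap} covers half of the distance from the classical bound to the conjectured value.
\end{enumerate}

\end{document}
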